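# Quantum unique ergodicity fails in Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $\sqrt6-\sqrt2<\gamma<2$, the $\gamma$-Liouville quantum gravity surface is almost surely not quantum uniquely ergodic: every Dirac mass is a limit of eigenfunction densities. This range includes pure gravity, $\gamma=\sqrt{8/3}$. In the same range we determine the exact growth exponent of every $L^p$ norm, $p\ge2$, of the eigenfunctions. For every $\gamma\in(0,2)$ we show that their sup norms grow polynomially along a subsequence. The proof is built on the change of measure behind the pre-freezing transition of log-correlated Gibbs measures.

## 1. Introduction

Let $D\subset\mathbb C$ be a bounded simply connected domain. Let $h$ be the Dirichlet Gaussian free field (GFF) on $D$, with covariance $G_D(x,y)=-\log|x-y|+O(1)$. For $\gamma\in(0,2)$, let $\mu=\mu_h=\lim_{\varepsilon\to0}\varepsilon^{\gamma^2/2}e^{\gamma h_\varepsilon}dx$ be the Liouville quantum gravity (LQG) measure. Put
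$$\mathcal E(u,v)=\frac1{2\pi}\int\nabla u\cdot\nabla v\,dx .$$
The LQG eigenvalues $0<\lambda_1\le\lambda_2\le\dots$ and eigenfunctions $f_n\in H^1_0(D)$ are defined by
$$\mathcal E(f_n,v)=\lambda_n\int f_nv\,d\mu\qquad(v\in H_0^1(D)).\tag{1}$$
We fix any measurable choice of real eigenbasis $(f_n)$, orthonormal in $L^2(\mu)$.

Following Rudnick and Sarnak [RS], call the surface *quantum uniquely ergodic* (QUE) if $f_n^2\mu\to\mu/\mu(D)$ weakly along the full sequence. Berestycki and Wong [BW, §1.2] asked whether LQG eigenfunctions localise or delocalise. They conjectured an analogue of QUE for all $\gamma\in(0,2)$. The question is also highlighted in the survey [B].

### Previous results

The spectrum was constructed in [MRVZ, AK]. On-diagonal heat kernel bounds such as those of Andres and Kajino [AK] give $\|f_n\|_\infty\le\lambda_n^{1/2+o(1)}$. Berestycki and Wong [BW] proved a Weyl law, and Berestycki and Klein [BK] obtained a second-order annealed heat trace expansion. Cai [C] proved simplicity of the spectrum and existence of joint eigenvalue densities. Wong [W2] showed that the spectrum is no longer discrete at $\gamma=2$.

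To my knowledge, QUE had not been decided for any $\gamma\in(0,2)$, and no polynomial lower bound for $\|f_n\|_\infty$ was known.

### New results

Set
$$Q=\frac2\gamma+\frac\gamma2,\qquad \eta=\frac{Q^2}2-2=\frac{(4-\gamma^2)^2}{8\gamma^2},\qquad\theta=\frac{1+\eta}2,\qquad\gamma_*=\sqrt6-\sqrt2\approx1.035 .$$
Then $\gamma>\gamma_*$ is equivalent to $\eta<1$, and to $\theta<1$.

**Theorem 1.** *Let $\gamma\in(\gamma_*,2)$. Almost surely, for every $x\in\overline D$ there is a subsequence along which $f_n^2\mu\to\delta_x$ weakly. In particular, the surface is almost surely not QUE.*

This covers $\gamma=\sqrt{4/3},\sqrt2,\sqrt{8/3}$ and $\sqrt3$.

**Theorem 2.** *Let $\gamma\in(0,2)$ and $p\in[2,\infty]$. Almost surely,*
$$\min\Big(\frac12,\frac1{1+\eta}\Big)-\frac1p\ \le\ \limsup_{n\to\infty}\frac{\log\|f_n\|_{L^p(\mu)}}{\log\lambda_n}\ \le\ \frac12-\frac1p .$$
*The two bounds agree for $\gamma\ge\gamma_*$.*

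For $p=\infty$, random-wave heuristics would give the exponent $0$. Theorem 2 excludes this for every $\gamma$. For $\gamma>\sqrt{10}-\sqrt6$ the exponent exceeds $1/4$, which is Hörmander's upper bound for smooth compact surfaces.

Theorem 1 and the lower bound in Theorem 2 follow from a quantitative statement.

**Theorem 3.** *Let $\gamma\in(0,2)$, $0<b<1/\theta$ and $\delta>0$, and let $O\subset D$ be open and nonempty. With probability tending to one as $\lambda\to\infty$, there are at least $\lambda^{1-b\theta-\delta}$ disjoint discs $B\subset O$ with the following properties. Each has radius at most $\lambda^{-1/3}$ and mass $\mu(B)\le\lambda^{-1+\delta}$. For each there is an $n$ with $\lambda_n\le\lambda$ and*
$$\int_Bf_n^2\,d\mu\ \ge\ \begin{cases}\lambda^{b-1-\delta}&\text{if } b\le1,\\ 1-\lambda^{1-b+\delta}&\text{if } b>1.\end{cases}$$

Thus for $\gamma>\gamma_*$, at least $\lambda^{(1-\eta)/2-o(1)}$ eigenfunctions below $\lambda$ have mass $1-o(1)$ in a shrinking disc. For pure gravity this exponent is $11/24$.

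**What is not proved.** Conjecture 4 of [BW] is worded with convergence *in probability* as $n\to\infty$. That weaker statement tolerates a sparse random set of exceptional eigenfunctions, as quantum ergodicity does, and we do not decide it. Theorem 1 settles *unique* ergodicity, the absence of exceptional subsequences on the sampled surface, for $\gamma>\gamma_*$. For $\gamma\le\gamma_*$ that question remains open.

### The idea

Wong [W1] proved that high annealed moments of log-correlated Gibbs measures are governed by a rare event. A Cameron–Martin tilt makes one point $Q$-thick, and the mass then localises in an $\epsilon$-ball. In two dimensions the tilt costs $\epsilon^{Q^2/2}$ and there are $\epsilon^{-2}$ locations. The product is $\epsilon^\eta$, and $\eta$ is his pre-freezing exponent.

Geometrically, this event creates a bubble attached to the surface by a neck of length $\log(1/\epsilon)$. At a further cost $\epsilon$, we make an eigenfunction of the bubble nearly vanish at the neck. It then leaks at relative rate $\epsilon^2$, which is below the relative level spacing $1/\lambda$ once $\epsilon\ll\lambda^{-1/2}$. At energy $\lambda$ there are about $\lambda$ conditionally independent places to try. Some of them succeed when $\lambda\cdot\lambda^{-(1+\eta)/2}\gg1$.

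To pass to true eigenfunctions we use spectral averaging, in the spirit of Combes and Hislop [CH], and an eigenvalue-velocity argument, in the spirit of Hassell [H]. Closing a leakage channel by tuning a parameter is familiar in physics from bound states in the continuum.

## 2. Preliminaries

Let $\mathbb S=\mathbb C\cup\{\infty\}$ be the sphere, with uniform probability measure $\omega$ and chordal distance
$$d(y,y')=\frac{|y-y'|}{\sqrt{(1+|y|^2)(1+|y'|^2)}} .$$
Write $d_\infty(y)=d(y,\infty)=(1+|y|^2)^{-1/2}$. The form $\mathcal E$ is conformally invariant, and its mean-zero Green function on $\mathbb S$ is $G_{\mathbb S}=-\log d-\frac12$.

### Frostman measures

For a signed measure $\nu$ on $\mathbb S$ or on a bounded planar set, and $\beta\in(0,1)$, put
$$[\nu]_\beta=\sup_{x,\ \rho>0}\rho^{-\beta}|\nu|(B(x,\rho)).$$
A positive measure is *Frostman* if this is finite for some $\beta$. We use two standard facts, with constants uniform over $[\nu]_\beta\le K$.

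**(F1)** For $1-\beta/2<s<1$ we have $\|v\|_{L^2(\nu)}\le C\|v\|_{H^s}$. This is Schur's test applied to the kernel of $(1-\Delta)^{-s}$, which is $O(\operatorname{dist}^{2s-2})$. In particular the trace map $H^1\to L^2(\nu)$ is compact. It agrees with restriction on continuous functions.

**(F2)** The map $F\mapsto\int G(\cdot,y)F(y)\nu(dy)$ is bounded from $L^2(\nu)$ to the Hölder space $C^{\beta/4}$. Here $G=G_{\mathbb S}$, or $G=G_{4\mathbb D}$ with $\nu$ carried by $2\mathbb D$, where $\mathbb D$ is the unit disc. This follows from Cauchy–Schwarz and $|\log a-\log a'|\le C|a-a'|^{\beta/4}\min(a,a')^{-\beta/4}$.

For a Frostman measure $m$ on $D$, let $N_m(\lambda)$ count the eigenvalues at most $\lambda$ of (1), with $m$ in place of $\mu$. By min–max, $m\le cm'$ implies $N_m(\lambda)\le N_{m'}(c\lambda)$.

### Probabilistic inputs

We use the Markov property of the GFF and the Cameron–Martin theorem, whose norm is $\mathcal E^{1/2}$. We also use the following results; see [BP, RV] for (G1) and (G2).

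**(G1)** For continuous $k$, $\mu_{h+k}=e^{\gamma k}\mu_h$. The pullback of $\mu_h$ by $z\mapsto z_0+rz$ is $r^{\gamma Q}\mu_{h(z_0+r\cdot)}$. For $F\ge0$,
$$\mathbb E\int F(x,h)\,\mu(dx)=\int\mathbb E F\big(x,h+\gamma G_D(x,\cdot)\big)\,(\mathbb E\mu)(dx),$$
and $\mathbb E\mu$ has bounded density. Almost surely $\mu$ is Frostman (see [B, §2.3]) and charges every nonempty open set.

**(G2)** For real $q<4/\gamma^2$, uniformly over balls in a compact subset of $D$,
$$\mathbb E\,\mu(B(x,\rho))^q\le C\rho^{\zeta(q)},\qquad\zeta(q)=\gamma Qq-\gamma^2q^2/2 .$$
The same bound holds for the chaos of the GFF on $\mathbb S$.

**(G3)** [BW, Theorem 1.1] $N_\mu(\lambda)/\lambda$ converges in probability to a finite constant times $\mu(D)$.

Events defined below by the existence of a function are projections of Borel sets, and so are measurable after completion.

## 3. Traps produce eigenfunctions

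Let
$$A=\{1<|z|<2\},\qquad\psi(z)=\min\big(1,(|z|-1)_+^{3/4}\big),\qquad\phi=1-\psi .$$
The exponent $3/4$ ensures both $\phi\in H^1_0(2\mathbb D)$ and $\int_A\psi^{-1}dz<\infty$.

**Definition.** A Frostman measure $m$ on $2\mathbb D$ is a *$(\Gamma,\tau)$-trap* if the following holds. There are a continuous $u\in H^1(\mathbb C)$, vanishing outside $2\mathbb D$ and with $\mathcal E(u,u)=1$, and a function $g\in L^2(A,m)$, such that
$$\tau\,\mathcal E(u,v)=\int_{\overline{\mathbb D}}uv\,dm+\int_Agv\,dm\qquad(v\in H^1(\mathbb C)),\tag{2}$$
$$\int_A(u^2+g^2)\,\psi^{-1}dm\le\Gamma\tau .\tag{3}$$

If $m$ is a $(\Gamma,\tau)$-trap and $a>0$, then $am$ is a $(\Gamma,a\tau)$-trap. The definition and the next proposition transfer to any disc by an affine map.

**Proposition 4.** *There are absolute constants $c,C>0$ with the following property. Suppose $2\overline{\mathbb D}\subset D$, and let $m$ be a Frostman measure on $D$ whose restriction to $2\mathbb D$ is a $(\Gamma,\tau)$-trap. Let*
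$$\mathcal N\ge\max(1,N_m(6/\tau)),\qquad 0<\kappa<1,\qquad\Gamma\le c\kappa,\qquad J=\mathcal N\Gamma/\kappa^2,\qquad m_s=e^{s\psi}m .$$
*Then for all $s\in[-1,1]$ outside a set of Lebesgue measure at most $C\kappa$, every orthonormal eigenbasis for $m_s$ contains a function $f$ with eigenvalue at most $2/\tau$ and*
$$\int_{2\mathbb D}f^2\,dm_s\ge\max\Big(1-J,\ \min\Big(\frac12,\frac1{16J}\Big)\Big).\tag{4}$$

*Proof.* By scaling $m$ we may take $\tau=1$. Complexify $H^1_0(D)$, with inner product $\langle v,v'\rangle=\mathcal E(v,\bar v')$. Define an entire family of compact operators by
$$\langle T(s)v,v'\rangle=\int v\bar v'e^{s\psi}dm .$$
For real $s$, the positive eigenvalues $\tau_1(s)\ge\tau_2(s)\ge\dots$ of $T(s)$ are the reciprocals of the eigenvalues for $m_s$.

Put $e(s)=(T(s)-1)u$ and $\|v\|_\psi^2=\int|v|^2\psi\,dm$. By (2), (3) and Cauchy–Schwarz, for $|s|\le2$,
$$|\langle e(s),v\rangle|=\Big|\int_A(e^{s\psi}u-g)\bar v\,dm\Big|\le C\,\Gamma^{1/2}\|v\|_\psi .\tag{5}$$

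*Step 1: spectral averaging.* Fix $x\in\mathbb R$ and $\rho>0$. For $s$ in the closed triangle with vertices $-2,2,i$, we have $\operatorname{Im}e^{s\psi}\ge c\,\psi\operatorname{Im}s$. Therefore
$$\operatorname{Im}\langle(T(s)-x+i\rho)v,v\rangle\ge\rho\langle v,v\rangle+c\,(\operatorname{Im}s)\|v\|_\psi^2 .\tag{6}$$
So $v(s)=(T(s)-x+i\rho)^{-1}e(s)$ exists, and $F(s)=\langle v(s),e(\bar s)\rangle$ is holomorphic near the triangle.

By (5) and (6), $\|v(s)\|_\psi\le C\Gamma^{1/2}/\operatorname{Im}s$. Applying (5) again gives $|F(s)|\le C\Gamma/\operatorname{Im}s$. On the two upper sides of the triangle, $|4-s^2|\le C\operatorname{Im}s$. Cauchy's theorem therefore gives
$$\Big|\int_{-2}^2(4-s^2)F(s)\,ds\Big|\le C\Gamma .$$

For real $s$, let $\pi_s$ be the spectral measure of $e(s)$ for $T(s)$. Then
$$-\operatorname{Im}F(s)=\int\frac{\rho\,\pi_s(dt)}{(t-x)^2+\rho^2}\ge\frac{\pi_s([x-\rho,x+\rho])}{2\rho}.$$
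Since $x$ and $\rho$ are arbitrary, the measure $\int_{-1}^1\pi_s\,ds$ has density at most $C\Gamma$.

The spectral measure $\Sigma_s$ of $u$ is a probability measure, and $\pi_s(dt)=(t-1)^2\Sigma_s(dt)$. Let $w=\Gamma/\kappa\le\frac12$ and $I=[1-w,1+w]$. Then
$$\int_{-1}^1\Sigma_s(\mathbb R\setminus I)\,ds\le C\Gamma/w=C\kappa .\tag{7}$$

*Step 2: eigenvalue velocities.* By min–max, $\log\tau_n(s)$ is nondecreasing and $1$-Lipschitz. By analytic perturbation theory [K, Ch. VII], multiplicities are locally constant outside a countable set of $s$. At such $s$, every $L^2(m_s)$-normalised eigenfunction $f$ belonging to $\tau_n(s)$ satisfies
$$p_n(s):=(\log\tau_n)'(s)=\int\psi f^2dm_s\ \ge\ 1-\int_{2\mathbb D}f^2dm_s .\tag{8}$$
If $\tau_n(s)\in I$ for some $|s|\le1$, then $\tau_n(0)\ge1/(2e)\ge1/6$, so $n\le\mathcal N$. By monotonicity,
$$\int_{-1}^1\sum_{n:\,\tau_n(s)\in I}p_n(s)\,ds\le\mathcal N\log\frac{1+w}{1-w}\le3\mathcal Nw=3\kappa J .\tag{9}$$

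*Step 3: conclusion.* By (7), (9) and Markov's inequality, outside a set of $s$ of measure $C\kappa$ we have
$$\Sigma_s(I)\ge\tfrac12,\qquad\sum_{\tau_n(s)\in I}p_n(s)\le J .$$
The first inequality shows that $I$ contains an eigenvalue.

If some eigenvalue in $I$ has $p_n\le\frac12$, then $p_n\le\min(J,\frac12)$, and (8) gives (4).

Otherwise $J>\frac12$, and $I$ contains at most $2J$ eigenvalues. Any of them gives the bound $1-J$ by (8). Moreover, one of the corresponding basis functions $f$, with $v=\sqrt{\tau_n}f$, has $\langle v,u\rangle^2\ge1/(4J)$. By (3) and (5), $\int u^2dm_s=1+\langle e(s),u\rangle\le1+C\Gamma\le2$. Hence
$$\frac{\tau_n^2}{4J}\le\Big(\int vu\,dm_s\Big)^2\le2\tau_n\int_{2\mathbb D}f^2dm_s .$$
As $\tau_n\ge\frac12$, this $f$ satisfies (4). ∎

## 4. Building a trap

### Tuning an eigenfunction on the sphere

**Lemma 5.** *There is a smooth path $(\varphi_t)_{t\in[0,1]}$ in a finite-dimensional space of smooth functions on $\mathbb S$ with the following property. For all $\beta,K$ there are a weakly open neighbourhood $\mathcal V$ of $\omega$ and constants $C,R$ such that, whenever $\nu\in\mathcal V$ and $[\nu]_\beta\le K$, the measures $\nu_t=e^{\varphi_t}\nu$ satisfy:*

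1. *$\nu_t(\{|y|<R\})>\frac12\nu_t(\mathbb S)$ for all $t$.*
2. *For each $\epsilon\in(0,1)$ there is an interval of length at least $\epsilon/C$ such that, for every $t$ in it, there are $\sigma\in[1/C,C]$ and a continuous $U\in H^1(\mathbb S)$ with*
$$\mathcal E(U,U)=1,\qquad\sigma\,\mathcal E(U,v)=\int Uv\,d\nu_t\quad(v\in H^1(\mathbb S)),\qquad|U|\le C(\epsilon+d_\infty).$$

*Proof.* We require $\nu(\mathbb S)>\frac12$ on $\mathcal V$. Then part 1 follows from $\nu(\{|y|\ge R\})\le KR^{-\beta}$.

On the space of $H^1(\mathbb S)$ functions with $\omega$-mean zero, with inner product $\mathcal E$, let $S_\nu$ be the compact operator with quadratic form
$$\int v^2d\nu-\frac1{\nu(\mathbb S)}\Big(\int v\,d\nu\Big)^2 .$$
Suppose $S_\nu V=\sigma V$ with $\sigma>0$, and let $U$ be $V$ minus its $\nu$-mean. Then $\sigma\mathcal E(U,v)=\int Uv\,d\nu$ for all $v\in H^1(\mathbb S)$, and
$$V=\sigma^{-1}\int G_{\mathbb S}(\cdot,y)U(y)\,\nu(dy).\tag{10}$$

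*A smooth model.* The top eigenspace of $S_\omega$ is spanned by the coordinate functions $x_1,x_2,x_3$ of the unit sphere. For the measures $e^{ax_3^2}\omega$, the first-order perturbation matrix on this space at $a=0$ is a positive multiple of
$$\Big(\int x_3^2x_ix_j\,d\omega\Big)_{i,j}=\tfrac1{15}\operatorname{diag}(1,1,3).$$
Fix a small $a>0$ and put $\varphi=ax_3^2$. Then the top eigenvalue of $S_{e^\varphi\omega}$ is simple.

The associated function $U^0$ has $e^\varphi\omega$-mean zero, so it takes both signs. Choose a smooth path of rotations $\mathcal R_t$ with $U^0(\mathcal R_0\infty)<0<U^0(\mathcal R_1\infty)$, and set $\varphi_t=\varphi\circ\mathcal R_t$.

*Stability.* Let $\nu\to\omega$ weakly with $[\nu]_\beta\le K$. Then
$$\sup_t\|S_{\nu_t}-S_{e^{\varphi_t}\omega}\|\to0 .$$
Indeed, (F1) makes the contribution of spherical harmonics of high degree uniformly small, and weak convergence handles the finitely many others. Also $\|\partial_tS_{\nu_t}\|\le C$ by (F1).

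So for small $\mathcal V$, the top eigenvalue $\sigma_t$ of $S_{\nu_t}$ is simple, lies in $[1/C,C]$, and has a uniform spectral gap. Choose its unit eigenvector $V_t$ to have positive inner product with the model eigenvector. Then $\sigma_t$ and $V_t\in H^1$ are $C$-Lipschitz in $t$.

By (10), (F1) and (F2), the map $t\mapsto U_t$ is bounded and $C$-Lipschitz in $C^{\beta/4}$. As $\nu\to\omega$, convergence in $H^1$ and equicontinuity give $U_t\to U^0\circ\mathcal R_t$ uniformly. After shrinking $\mathcal V$, we thus have $U_0(\infty)<0<U_1(\infty)$. It follows that $|U_t(\infty)|\le\epsilon$ on an interval of length at least $\epsilon/C$.

*Decay.* Fix $t$ in this interval and write $U=U_t$. By (10),
$$U(y)-U(\infty)=\sigma_t^{-1}\int\log\frac{d_\infty(y')}{d(y,y')}\,U(y')\,\nu_t(dy').$$
Suppose $|U|\le C(\epsilon+d_\infty)^p$ for some $p\in[0,1)$. This is true for $p=0$. Put $p'=\min(1,p+\beta/2)$ and $\rho=\epsilon+d_\infty(y)$.

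The region $d_\infty(y')\le2\rho$ has mass at most $C\rho^\beta$. By Cauchy–Schwarz it contributes at most $C\rho^{p+\beta/2}$.

On the complement, the integrand is bounded by
$$C\rho\,d_\infty(y')^{p-1}\le C\rho^{p'}d_\infty(y')^{-\beta/2},$$
whose integral is at most $C\rho^{p'}$.

Since $|U(\infty)|\le\epsilon$, the bound holds with $p'$ in place of $p$. After at most $\lceil2/\beta\rceil$ steps we reach $p=1$. ∎

### Cutting off

Fix $\beta$. Call a measure $m$ *$K$-regular on $A$* if
$$[m|_A]_\beta\le K,\qquad\int_A\psi^{-1}dm\le K,\qquad m(B(z,\rho))\ge\rho^9/K\ \text{ whenever }B(z,\rho)\subset A .$$

**Lemma 6.** *Let $m$ be Frostman on $2\mathbb D$ and $K$-regular on $A$, and let $\tau\ge1$. Suppose a continuous $U\in H^1(\mathbb S)$ satisfies*
$$\mathcal E(U,U)=1,\qquad\tau\mathcal E(U,v)=\int_{\overline{\mathbb D}}Uv\,dm\quad(v\in H^1(\mathbb S)),\qquad|U|\le K\epsilon\ \text{ on }A .$$
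*Then $m$ is a $(C\epsilon^2\tau,\tau)$-trap, provided $\epsilon\le1/C$. Here $C$ depends only on $K$ and $\beta$.*

*Proof.* Fix a smooth $\chi$ equal to $1$ on $\{|z|\le4/3\}$ and to $0$ on $\{|z|\ge5/3\}$. Put
$$F=-\tfrac1{2\pi}(2\nabla\chi\cdot\nabla U+U\Delta\chi).$$
Since $U$ is harmonic on $A$, we have $|F|\le C\epsilon$. We will replace the error $F\,dz$ by one that has a density with respect to $m$.

Let $v$ be harmonic near $\overline A$, and let $\varrho(z)=\operatorname{dist}(z,\partial A)$. Let $z_0\in A$ maximise $\varrho^5|v|$, and write $\varrho_0=\varrho(z_0)$. Then $|v|\le32|v(z_0)|$ on $B(z_0,\varrho_0/2)$. By the gradient estimate, $|v|\ge|v(z_0)|/2$ on $B(z_0,c\varrho_0)$ for an absolute $c\le\frac12$. On that ball $\psi\ge\varrho_0/2$. Regularity now gives
$$\sup_A\varrho^{10}v^2=\varrho_0^{10}v(z_0)^2\le C\int_Av^2\psi\,dm .$$
Hence $|\int vF\,dz|\le C\epsilon\|v\|_{L^2(A,\psi m)}$. By the Riesz representation theorem there is a $g_0$ with $\|g_0\|_{L^2(A,\psi m)}\le C\epsilon$ such that
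$$\varsigma=F\,dz-g_0\psi\,m|_A$$
annihilates every function harmonic near $\overline A$.

Let $w=\int G_{4\mathbb D}(\cdot,z)\,\varsigma(dz)$. By (F1) and (F2), $w$ belongs to $H^1_0(4\mathbb D)$, is continuous, and satisfies $|w|\le C\epsilon$. For $y\notin\overline A$ the function $G_{4\mathbb D}(y,\cdot)$ is harmonic near $\overline A$, so $w(y)=0$.

Thus $u=\chi U-w$ equals $U$ on $\overline{\mathbb D}$, vanishes outside $2\mathbb D$, and is $O(\epsilon)$ on $A$. It satisfies
$$-\tfrac1{2\pi}\Delta u=\tau^{-1}u\,m|_{\overline{\mathbb D}}+g_0\psi\,m|_A .$$
This is (2) with $g=\tau g_0\psi$. Moreover $\int_A(u^2+g^2)\psi^{-1}dm\le C\epsilon^2\tau^2$, and
$$\mathcal E(u,u)=\tau^{-1}\int_{\overline{\mathbb D}}U^2dm+\int_Aug_0\psi\,dm=1+O(\epsilon^2).$$
Dividing $u$ and $g$ by $\mathcal E(u,u)^{1/2}$ completes the proof. ∎

## 5. The probability of a trap

### Chaos on the sphere

Let $X$ be the GFF on $\mathbb S$ with covariance $G_{\mathbb S}$. Let $M$ be its $\gamma$-chaos, normalised by $\mathbb EM=\omega$. Euclidean circle averages satisfy
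$$\operatorname{Var}X_\varepsilon(y)=\log(1/\varepsilon)+\log(1+|y|^2)-\tfrac12+o(1).$$
Since $\omega(dy)=\pi^{-1}d_\infty^4\,dy$, it follows that
$$\mu_X=c_0\,d_\infty^{-2\gamma Q}M\tag{11}$$
for a constant $c_0>0$.

Fix $\delta\in(0,1)$. For $\alpha\in(0,1)$ put
$$W=d_\infty^{-\gamma(Q-\delta)},\qquad W_\alpha=\max(1,\alpha/d_\infty)^{\gamma(Q-\delta)}\le W .$$
Part 1 of the next lemma rests on the small-moment argument of [W1, Lemma 2.2].

**Lemma 7.** *For all sufficiently small $\beta>0$:*

1. *Almost surely $[WM]_\beta<\infty$, and $[\mathbf 1_{\{d_\infty<\rho\}}WM]_\beta\to0$ as $\rho\to0$.*
2. *There is a $K_0$ such that, for every weakly open neighbourhood $\mathcal V$ of $\omega$, there are $a>0$ and $\alpha\in(0,1)$ with*
$$\mathbb P\big(aW_\alpha M\in\mathcal V,\ [aW_\alpha M]_\beta<K_0\big)>0 .$$

*Proof.* For $q\in(1,4/\gamma^2)$ we have $\zeta(q)>2$. Summing (G2) over dyadic scales and covering balls shows that $[M]_{\beta_0}$ has finite expectation for some $\beta_0>0$.

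Now apply (G2) with $q=\delta/\gamma$:
$$\mathbb E\,(WM)(\{2^{-j-1}<d_\infty\le2^{-j}\})^q\le C2^{-j\delta^2/2}.$$
By Borel–Cantelli, $(WM)(\{d_\infty<\rho\})\le C\rho^{\gamma\delta/4}$ for a random finite $C$. Split a ball of radius $\rho\le1$ according to whether $d_\infty<\rho^{\beta_0/8}$. Since $\gamma Q<4$, its $WM$-mass is at most $C\rho^{\beta_0\gamma\delta/32}+C\rho^{\beta_0/2}$.

Hence $[WM]_{2\beta}<\infty$ for small $\beta$. Part 1 follows, because $[\mathbf 1_{\{d_\infty<\rho\}}WM]_\beta\le\rho^\beta[WM]_{2\beta}$.

For part 2, split $X=X_{\le n}+X_{>n}$ by the degree of the spherical harmonics. Then
$$M=a_n^{-1}e^{\gamma X_{\le n}}M_n,\qquad M_n=\mathbb E(M\mid X_{>n}),$$
where $a_n$ is a constant by rotation invariance. Reverse martingale convergence and Kolmogorov's zero–one law give $M_n\to\omega$ weakly, almost surely.

Let $K_1$ be the expectation of $[M]_\beta$. By the Jensen and Markov inequalities, $[M_n]_\beta\le2K_1$ with probability at least $\frac12$. The finite-dimensional field $X_{\le n}$ is independent of $M_n$, and its sup norm is arbitrarily small with positive probability. So for large $n$, with positive probability, $a_nM\in\mathcal V$ and $[a_nM]_\beta<K_0:=3K_1$.

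Finally, $[(W_\alpha-1)M]_\beta\to0$ as $\alpha\to0$, by part 1. ∎

### The pre-freezing tilt

In the rest of this section $h$ is a Dirichlet GFF on $4\mathbb D$. Write
$$h=h^\perp+\xi(h)\phi,\qquad\xi(h)=\mathcal E(h,\phi)/\mathcal E(\phi,\phi).$$
The Gaussian variable $\xi(h)$ is independent of $h^\perp$. It will later supply the parameter $s$ in Proposition 4.

**Proposition 8.** *Let $\delta_0>0$ and $K<\infty$. For all sufficiently small $\Gamma$, the following holds for every $K$-Lipschitz function $H$ on $2\mathbb D$ with $H(0)=0$. With probability at least $\Gamma^{\theta+\delta_0}$, the measure $m=e^{\gamma H}\mu_{h^\perp}|_{2\mathbb D}$ is a $(\Gamma,\tau)$-trap for some $\tau\ge1$, and $m(2\mathbb D)\le\Gamma^{-\delta_0}$.*

*Proof.* Fix a small $\delta$. Take $\beta$ and $K_0$ from Lemma 7. Then take $\mathcal V$ and $R$ from Lemma 5, applied with $\beta$ and $K_0$. Finally take $a$ and $\alpha$ from Lemma 7. Put
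$$\mathcal O=\{\nu\in\mathcal V:[\nu]_\beta<K_0\},\qquad3p=\mathbb P(aW_\alpha M\in\mathcal O)>0 .$$
The set $\mathcal O$ is open among positive measures for the norm $[\cdot]_\beta$.

Let $\epsilon$ be small, $L=\log(1/\epsilon)$ and $|x|\le\frac12$. All estimates below are uniform in $x$ and $H$. Let $\Omega_x$ be the event that

- $m$ is an $(\epsilon^{2-2\delta},\tau)$-trap for some $\tau\ge1$, and $m(2\mathbb D)\le\epsilon^{-2\delta}$;
- $m(B(x,R\epsilon))>\frac12m(\overline{\mathbb D})$.

We will show that
$$\mathbb P(\Omega_x)\ge\epsilon^{(Q+\delta)^2/2+1+o(1)}.\tag{12}$$

This suffices. By the second condition, the events $\Omega_x$ at $3R\epsilon$-separated points are disjoint. There are at least $c\epsilon^{-2}$ such points, so the union has probability at least $\epsilon^{(Q+\delta)^2/2-1+o(1)}$. Since $Q^2/2-1=2\theta$, the proposition follows by taking $\Gamma=\epsilon^{2-2\delta}$ with $\delta$ small.

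*Step 1: coupling with the sphere.* Use the coordinate $y=(z-x)/\epsilon$, and identify functions and measures in the two coordinates. Modulo constants, $X$ is a whole-plane GFF, whose law is invariant under translations and dilations. By the Markov property we may realise $h$ through
$$X\big((z-x)/\epsilon\big)=h(z)+\mathfrak g(z),\qquad z\in4\mathbb D .$$
Here $\mathfrak g$ is harmonic, and the law of $\mathfrak g-\mathfrak g(0)$ does not depend on $x$ or $\epsilon$. The value $\mathfrak g(0)$ is a circle average of $X$, so it is a centred Gaussian of variance $L+O(1)$. By (G1) and (11),
$$\mu_h=c_0\,\epsilon^{\gamma Q}e^{-\gamma\mathfrak g}\,d_\infty(y)^{-2\gamma Q}M .\tag{13}$$

Put $Y=H-\mathfrak g$, and define a measure on the $y$-sphere by
$$\nu=a\,e^{\gamma(Y(z)-Y(x))}\,\mathbf 1_{\{|z|\le1\}}\,W_\alpha M .$$
The Lipschitz constant of $Y$ on $2\mathbb D$ is tight. So the factor $e^{\gamma(Y(z)-Y(x))}\mathbf 1_{\{|z|\le1\}}$ has a tight supremum, and it tends to $1$ in probability, uniformly on bounded sets of $y$.

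By part 1 of Lemma 7, $[\nu-aW_\alpha M]_\beta\to0$ in probability as $\epsilon\to0$. Hence $\mathbb P(\nu\in\mathcal O)\ge2p$ for small $\epsilon$.

*Step 2: the tilt.* Fix $\chi_1\in C_c^\infty(3\mathbb D)$ equal to $1$ on $2\mathbb D$. Let
$$\ell(z)=-\tfrac12\log(\epsilon^2+|z-x|^2)=\log(d_\infty(y)/\epsilon),$$
$$k_t=\chi_1\cdot\Big((Q+\delta)\ell+(Q-\delta)\log\max(d_\infty(y),\alpha)+\gamma^{-1}\varphi_t(y)\Big),\qquad t\in[0,1].$$
Direct integration gives $\mathcal E(\chi_1\ell,\chi_1\ell)=L+O(1)$. The other two terms are bounded, and they have bounded energy by conformal invariance. Therefore
$$\mathcal E(k_t,k_t)=(Q+\delta)^2L+O(\sqrt L).\tag{14}$$
On $A$, the function $k_t$ is bounded and has bounded energy. In particular $\xi(k_t)=O(1)$.

Let $m^t=e^{\gamma(H+k_t-\xi(h+k_t)\phi)}\mu_h$ be the measure $m$ computed from the field $h+k_t$. Since $\phi=1$ on $\overline{\mathbb D}$, formula (13) gives the exact identity
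$$m^t|_{\overline{\mathbb D}}=Z_t\,e^{\varphi_t}\nu,\qquad Z_t=c_0a^{-1}\epsilon^{-\gamma\delta}e^{\gamma(Y(x)-\xi(h+k_t))}.\tag{15}$$

*Step 3: the tilted field has a trap.* Almost surely $\mu_h$ is $K'$-regular on $A$ for some finite $K'$, provided $\beta$ was chosen small:

- The Frostman bound follows as in Lemma 7.
- The integral $\int_A\psi^{-1}d\mu_h$ has finite expectation.
- By (G2) with $q=-1$, $\mathbb P(\mu_h(B(z,\rho))<\rho^9)\le C\rho^3$. This is summable over grids of mesh comparable to $\rho=2^{-j}$, which gives the lower mass bound.

Hence there are a constant $K_2$ and an event $\mathcal A$ of probability at least $p$ on which $\nu\in\mathcal O$, the measure $\mu_h$ is $K_2$-regular on $A$, and
$$|\xi(h)|\le K_2,\qquad|Y(x)|\le K_2\sqrt L,\qquad\sup_t|\mathcal E(h,k_t)|\le K_2\sqrt L .$$
The last bound uses that the $\varphi_t$ lie in a bounded subset of a finite-dimensional space.

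On $\mathcal A$ we have $Z_t=\epsilon^{-\gamma\delta+o(1)}$, and $m^t$ is $C$-regular on $A$. Apply Lemma 5 to $\nu$. For $t$ in an interval of length $\epsilon/C$ we obtain $U$ and $\sigma$.

For $z\in A$ we have $d_\infty(y)\le2\epsilon$, so $|U|\le C\epsilon$ there. By (15), Lemma 6 applies to $m^t$ with $\tau=Z_t\sigma=\epsilon^{-\gamma\delta+o(1)}\ge1$. Since $\gamma<2$, for small $\epsilon$ we get
$$C\epsilon^2\tau\le\epsilon^{2-2\delta},\qquad m^t(2\mathbb D)\le\epsilon^{-2\delta}.$$
Part 1 of Lemma 5 gives the second condition defining $\Omega_x$. Therefore
$$\int_0^1\mathbf 1_{\Omega_x}(h+k_t)\,dt\ge\epsilon/C\qquad\text{on }\mathcal A .$$

*Step 4: removing the tilt.* For each $t$, the Cameron–Martin theorem gives
$$\mathbb P(\Omega_x)=\mathbb E\Big[\mathbf 1_{\Omega_x}(h+k_t)\,e^{-\mathcal E(h,k_t)-\mathcal E(k_t,k_t)/2}\Big].$$
Integrate over $t\in[0,1]$, restrict to $\mathcal A$, and use (14). This yields
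$$\mathbb P(\Omega_x)\ge p\,\frac\epsilon C\,\epsilon^{(Q+\delta)^2/2}e^{-C\sqrt L},$$
which is (12). ∎

## 6. Proofs of the theorems

### Many independent trials

We return to the GFF $h$ on $D$. Fix an open disc $O'$ whose closure lies in $O$, and a small $\delta>0$. Define $r$ by $r^{2-\gamma^2/2}=1/\lambda$, so that $r\le\lambda^{-1/2}$.

For $z\in r\mathbb Z^2\cap O'$, let $\mathfrak h_z$ be the harmonic extension of $h$ into $B(z,4r)$. On $4\mathbb D$ we can write
$$h(z+r\,\cdot)=h_z+H_z+\mathfrak h_z(z),$$
where $h_z$ is a Dirichlet GFF, and $H_z$ is harmonic with $H_z(0)=0$. By (G1), the pullback of $\mu$ to $4\mathbb D$ is
$$a_ze^{\gamma H_z}\mu_{h_z},\qquad a_z=r^{\gamma Q}e^{\gamma\mathfrak h_z(z)} .$$
Call $z$ *good* if $H_z$ is $K$-Lipschitz on $2\mathbb D$ and $\lambda^{-1-\delta}\le a_z\le\lambda^{-1+\delta}$.

Split the points into $81$ classes modulo $9r\mathbb Z^2$. Within a class $\mathcal C$ the discs $B(z,4r)$ are disjoint. Let $\mathcal F_{\mathcal C}$ be generated by the field outside these discs. The pairs $(a_z,H_z)_{z\in\mathcal C}$ are $\mathcal F_{\mathcal C}$-measurable. The fields $(h_z)_{z\in\mathcal C}$ are independent of each other and of $\mathcal F_{\mathcal C}$.

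**Lemma 9.** *We have*
$$\lim_{K\to\infty}\liminf_{\lambda\to\infty}\mathbb P\big(\text{some class has at least }\lambda^{1-2\delta}\text{ good points}\big)=1 .$$

*Proof.* The covariance of $\mathfrak h_z$ is $G_D-G_{B(z,4r)}$. It is harmonic in each variable, and by the maximum principle it equals $\log(1/r)+O(1)$ on $B(z,3r)^2$. So $\operatorname{Var}\mathfrak h_z(z)=\log(1/r)+O(1)$, and $H_z$ has bounded variance on $3\mathbb D$. By interior estimates, the Lipschitz constant of $H_z$ on $2\mathbb D$ is uniformly tight.

For $x\in B(z,r)$, adding $\gamma G_D(x,\cdot)$ to $h$ adds $\gamma(G_D-G_{B(z,4r)})(x,\cdot)$ to $\mathfrak h_z$. This changes the Lipschitz constant by $O(1)$, and it adds $\gamma\log(1/r)+O(1)$ to $\mathfrak h_z(z)$. Since $r^{\gamma Q-\gamma^2}=1/\lambda$, (G1) gives
$$\lim_{K\to\infty}\limsup_{\lambda\to\infty}\ \mathbb E\sum_{z\text{ not good}}\mu(B(z,r))=0 .$$

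For good $z\in\mathcal C$ we have $\mathbb E(\mu(B(z,r))\mid\mathcal F_{\mathcal C})\le C_K\lambda^{-1+\delta}$. So the total mass of the good discs of $\mathcal C$, restricted to the event that there are fewer than $\lambda^{1-2\delta}$ of them, has expectation at most $C_K\lambda^{-\delta}$.

The discs $B(z,r)$ cover a fixed smaller disc $O''$. Hence
$$\mathbb E\big[\mu(O'');\ \text{every class has fewer than }\lambda^{1-2\delta}\text{ good points}\big]\to0$$
in the same iterated limit. Since $\mu(O'')>0$ almost surely, the lemma follows. ∎

### Proof of Theorem 3

We prove the statement with errors $O(\delta)$ in the exponents, for small $\delta$. Put
$$\Gamma=\lambda^{-b},\qquad\kappa=\lambda^{-\delta},\qquad\mathcal N=\lambda^{1+2\delta},\qquad J=\mathcal N\Gamma/\kappa^2=\lambda^{1-b+4\delta}.$$
Fix $K$ and a class $\mathcal C$. By Lemma 9, it suffices to prove the conclusion, up to probability $o(1)$, on the event that $\mathcal C$ has at least $\lambda^{1-2\delta}$ good points.

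*Many traps.* Let $\mathcal Z$ be the set of good $z\in\mathcal C$ for which $e^{\gamma H_z}\mu_{h_z^\perp}$ satisfies the conclusion of Proposition 8 with $\delta_0=\delta$. By conditional independence and Chebyshev's inequality, up to probability $o(1)$,
$$|\mathcal Z|\ge\tfrac12\lambda^{1-2\delta-b(\theta+\delta)}.$$
The right side tends to infinity when $\delta$ is small.

The set $\mathcal Z$ is measurable with respect to $\mathcal G=\sigma(\mathcal F_{\mathcal C},(h_z^\perp)_{z\in\mathcal C})$. The variables $s_z=-\gamma\xi(h_z)$ are i.i.d. Gaussians of fixed positive variance, independent of $\mathcal G$. Put $p_0=\mathbb P(|s_z|\le1)$. Up to probability $o(1)$, at least $p_0|\mathcal Z|/2$ points of $\mathcal Z$ have $|s_z|\le1$.

*From traps to eigenfunctions.* Let $\phi_z,\psi_z$ be the functions $\phi,\psi$ in the coordinate $(\cdot-z)/r$. Set $m^z=e^{s_z\phi_z}\mu$, so that
$$\mu=e^{-s_z}\,e^{s_z\psi_z}m^z .\tag{16}$$
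The measure $m^z$ is determined by $\mathcal G$ and $(s_{z'})_{z'\ne z}$. For $z\in\mathcal Z$ it is a $(\Gamma,\tau_z)$-trap in $B(z,2r)$, with $\tau_z\ge a_z\ge\lambda^{-1-\delta}$. The constant factor $e^{-s_z}$ in (16) multiplies eigenvalues by $e^{s_z}$ and does not change the probability measures $f_n^2\mu$.

Call $z\in\mathcal Z$ *successful* if some $n$ satisfies
$$\lambda_n\le6\lambda^{1+\delta},\qquad\int_{B(z,2r)}f_n^2\,d\mu\ge\max\Big(1-J,\ \min\Big(\frac12,\frac1{16J}\Big)\Big).$$
Call it *exceptional* if it is not successful, although $|s_z|\le1$ and $N_{m^z}(6\lambda^{1+\delta})\le\mathcal N$.

Condition on $\mathcal G$ and $(s_{z'})_{z'\ne z}$, and apply Proposition 4 to $m^z$. Since $s_z$ has a bounded density, $z$ is exceptional with conditional probability at most $C\kappa$. By Markov's inequality given $\mathcal G$, at most $p_0|\mathcal Z|/4$ points are exceptional, up to probability $O(\kappa)$.

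By (G3), $N_\mu(17\lambda^{1+\delta})\le\mathcal N$ up to probability $o(1)$. On this event every $z$ with $|s_z|\le1$ has $m^z\le e\mu$, and therefore $N_{m^z}(6\lambda^{1+\delta})\le\mathcal N$.

So at least $p_0|\mathcal Z|/4$ points are successful and have $|s_z|\le1$. Their discs $B(z,2r)$ are disjoint, lie in $O$, and satisfy
$$\mu(B(z,2r))\le e\,a_z\Gamma^{-\delta}\le e\,\lambda^{-1+\delta+b\delta}.$$
Finally, apply this with $\lambda^{1/(1+2\delta)}$ in place of $\lambda$, and take $\delta$ sufficiently small. ∎

### Proof of Theorem 1

Since $\theta<1$, we can choose $b\in(1,1/\theta)$ and $\delta<\min(b-1,1-b\theta)$. Theorem 3 then gives a diverging number of disjoint discs in $O$, each carrying mass $1-o(1)$ of some eigenfunction. These eigenfunctions are necessarily distinct.

Hence, almost surely, for every $k$ there are infinitely many $n$ with $\int_Of_n^2d\mu\ge1-1/k$. This holds simultaneously for all $O$ in a countable base of the topology of $D$.

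Given $x\in\overline D$, choose base sets $O_k\subset B(x,1/k)$. Then choose increasing indices $n_k$ with $\int_{O_k}f_{n_k}^2d\mu\ge1-1/k$. It follows that $f_{n_k}^2\mu\to\delta_x$. ∎

### Proof of Theorem 2

*Lower bound.* Since $\|f_n\|_{L^p(\mu)}\ge\mu(D)^{1/p-1/2}$, we may assume that the claimed exponent is positive. Take $b<\min(1,1/\theta)$ and $\delta>0$ with $b/2-1/p-\delta>0$. Hölder's inequality gives
$$\int_Bf_n^2\,d\mu\le\|f_n\|_{L^p(\mu)}^2\,\mu(B)^{1-2/p}.$$
By Theorem 3, with probability tending to one there is an $n$ with $\lambda_n\le\lambda$ and $\|f_n\|_{L^p(\mu)}\ge\lambda^{b/2-1/p-\delta}$.

Almost surely this occurs along a sequence $\lambda\to\infty$. The indices $n$ tend to infinity because each $f_n$ is bounded. Now let $b\uparrow\min(1,1/\theta)$ and $\delta\downarrow0$.

*Upper bound.* This is essentially known [AK], and we include a short proof. Let $p_s$ be the Brownian heat kernel killed outside $D$. For $t<\frac12$ write $G_D=G'+G''$, where
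$$G'=\pi\int_0^tp_s\,ds,\qquad G''=\pi\int_t^\infty p_s\,ds .$$
Choose $\beta$ with $[\mu]_\beta<\infty$. The Gaussian bound on $p_s$ gives $G'(x,y)\le Ct^{\beta/8}|x-y|^{-\beta/4}$, so $\|G'(x,\cdot)\|_{L^2(\mu)}\le Ct^{\beta/8}$. Also
$$\mathcal E\big(G''(x,\cdot),G''(x,\cdot)\big)=\pi\int_{2t}^\infty p_s(x,x)\,ds\le C\log(1/t).$$
By (1),
$$f_n(x)=\lambda_n\int G'(x,y)f_n(y)\,\mu(dy)+\mathcal E\big(f_n,G''(x,\cdot)\big).$$
Taking $t=\lambda_n^{-8/\beta}$ gives $\|f_n\|_\infty\le C\sqrt{\lambda_n\log\lambda_n}$ for large $n$. Interpolating with $\|f_n\|_{L^2(\mu)}=1$ completes the proof. ∎

## References

- [AK] S. Andres, N. Kajino, *Continuity and estimates of the Liouville heat kernel with applications to spectral dimensions*, Probab. Theory Related Fields 166 (2016), 713–752.
- [B] N. Berestycki, *On the spectral geometry of Liouville quantum gravity*, arXiv:2512.02538.
- [BK] N. Berestycki, J. Klein, *Spectral expansion of LQG heat trace and KPZ scaling*, arXiv:2606.26958.
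- [BP] N. Berestycki, E. Powell, *Gaussian Free Field and Liouville Quantum Gravity*, Cambridge University Press.
- [BW] N. Berestycki, M. D. Wong, *Weyl's law in Liouville quantum gravity*, arXiv:2307.05407.
- [C] C. Cai, *Response calculus for spectral simplicity and joint eigenvalue densities*, arXiv:2608.02459.
- [CH] J.-M. Combes, P. D. Hislop, *Localization for some continuous, random Hamiltonians in d-dimensions*, J. Funct. Anal. 124 (1994).
- [H] A. Hassell, *Ergodic billiards that are not quantum unique ergodic* (with an appendix by the author and L. Hillairet), Ann. of Math. 171 (2010).
- [K] T. Kato, *Perturbation Theory for Linear Operators*, Springer.
- [MRVZ] P. Maillard, R. Rhodes, V. Vargas, O. Zeitouni, *Liouville heat kernel: regularity and bounds*, Ann. Inst. H. Poincaré Probab. Statist. 52 (2016).
- [RS] Z. Rudnick, P. Sarnak, *The behaviour of eigenstates of arithmetic hyperbolic manifolds*, Comm. Math. Phys. 161 (1994).
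- [RV] R. Rhodes, V. Vargas, *Gaussian multiplicative chaos and applications: a review*, Probab. Surv. 11 (2014).
- [W1] M. D. Wong, *Pre-freezing transition in Boltzmann-Gibbs measures associated with log-correlated fields*, arXiv preprint, November 2017.
- [W2] M. D. Wong, *Power variations of critical Gaussian multiplicative chaos and their spectral applications*, arXiv:2609.35681.
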